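\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\ee}{\varepsilon}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\iii}{\mathcal{I}}
\newcommand{\mmm}{\mathcal{M}}
\newcommand{\nnn}{\mathcal{N}}
\newcommand{\node}{\mathbf{n}}
\newcommand{\hull}{\mathrm{Hull}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\ot}{\mathrm{o}}
\newcommand{\ld}{\mathrm{ld}}

\begin{document}

\title{On compact filling families of finite subsets of $\omega_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext[1]{2020 \textit{Mathematics Subject Classification}:
03E02, 03E05, 03E35, 46B26.}

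\maketitle

\begin{abstract}
A hereditary family $\fff$ of finite subsets of a set $X$ is
$\ee$-filling if every finite $A\subseteq X$ has a subset in $\fff$
with at least $\ee|A|$ elements. D. H. Fremlin asked how large $X$
must be for every such family to contain all finite subsets of some
infinite set. We show that if Jensen's principle $\square_{\omega_1}$
holds, then $\omega_2$ is not large enough, for any $\ee<1$. It
follows that a positive answer for $\omega_2$ requires a Mahlo
cardinal, and that Martin's axiom with $\mathfrak{c}=\omega_2$ does
not give a positive answer for the Cantor set.
\end{abstract}

\section{Introduction}

Fix a set $X$ and $0<\ee<1$. A family $\fff\subseteq[X]^{<\omega}$ is
\textit{$\ee$-filling} over $X$ if it is closed under subsets and
every finite $A\subseteq X$ contains a member of $\fff$ of
cardinality at least $\ee|A|$. It is \textit{compact} if no infinite
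$Y\subseteq X$ satisfies $[Y]^{<\omega}\subseteq\fff$. Following
D. H. Fremlin \cite{F}, we write $P(\kappa,\omega)$ for the statement
that there is no compact $1/2$-filling family over $\kappa$.
Fremlin's Problem DU asks, in particular, for which cardinals this
statement is true. The Schreier family refutes $P(\omega,\omega)$,
while $P(\mathfrak{c},\omega)$ is consistent relative to large
cardinals (\cite{F}, Corollary 6D). P. Dodos and V. Kanellopoulos
\cite{DK} proved in ZFC that no $C$-measurable filling family over
the Cantor set $\ccc$ is compact. This leaves the question whether
the large cardinals in the first result, and the definability in the
second, are needed.

The counterexamples in the literature concern weaker requirements.
Under the Continuum Hypothesis there is a $1/2$-filling family over
$\omega_1$ which does not contain $[Y]^{<\omega}$ for any
\textit{uncountable} $Y$, and in ZFC there are compact families over
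$\mathfrak{c}$ of any prescribed sublinear density (\cite{F}, 1C and
4B). Every cardinal below the first $\omega$-Erd\H{o}s cardinal
carries a compact hereditary family which has arbitrarily large
members inside every infinite set \cite{LT}; see also \cite{BLT}.
Further partial results are in \cite{AD}, \cite{D} and \cite{DP}. We
know of no published example, even a consistent one, of a compact
filling family over an uncountable set. Our main result gives such
families over the first two uncountable cardinals.
\bigskip

\noindent \textbf{Theorem A.} \textit{Assume $\square_{\omega_1}$.
Then for every $0<\ee<1$ there exists a compact $\ee$-filling family
over $\omega_2$.}
\bigskip

\noindent Over $\omega_1$ the same proof needs no hypothesis (see
Theorem \ref{t1} in the main text). The construction rests on
S. Todor\v{c}evi\'{c}'s walks on ordinals and on his function $\rho$
\cite{T1,T2}. To every finite $A\subseteq\omega_2$ we attach a
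non-negative function on $A$ whose mean is bounded by an absolute
constant, and we discard the points where this function is large.
The bound on the mean comes from a counting argument for walks (Lemma
\ref{lcount}). Most of the work goes into showing that the function
cannot stay bounded at every point of a fixed infinite set as $A$
varies.

Our second result concerns the questions raised above.
\bigskip

\noindent \textbf{Theorem B.} \textit{If $P(\omega_2,\omega)$ holds,
then $\omega_2$ is a Mahlo cardinal in $L$. Moreover, if ZFC is
consistent, then so is ZFC together with Martin's axiom,
$\mathfrak{c}=\omega_2$ and the existence, for every $0<\ee<1$, of a
compact $\ee$-filling family over $\ccc$.}
\bigskip

\noindent Thus Fremlin's conclusion for the Cantor set cannot be
obtained without large cardinals as long as
$\mathfrak{c}\leq\omega_2$. We do not settle the problem for
cardinals above $\omega_2$. The last section contains an application
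to Ces\`{a}ro summability in Banach spaces.

\section{Preliminaries}

Throughout the paper $\kappa$ is $\omega_1$ or $\omega_2$, and
$\vec{C}=(C_\alpha)_{\alpha<\kappa}$ is a sequence with the following
properties. We have $C_0=\varnothing$ and $C_{\alpha+1}=\{\alpha\}$.
If $\alpha$ is a limit ordinal, then $C_\alpha$ is closed and
unbounded in $\alpha$ and $\otp(C_\alpha)\leq\omega_1$. Finally,
$C_\alpha=C_\beta\cap\alpha$ whenever $\alpha<\beta$ is a limit point
of $C_\beta$. For $\kappa=\omega_1$ any ladder system will do. For
$\kappa=\omega_2$ the existence of $\vec{C}$ is Jensen's principle
$\square_{\omega_1}$ \cite{J}. We put $\ot(\alpha)=\otp(C_\alpha)$ if
$C_\alpha$ is countable and $\ot(\alpha)=0$ otherwise. By convention
$\sup\varnothing=0$.

The \textit{walk} from $z$ to $\beta\leq z$ is the sequence
$z=z_0>\dots>z_n=\beta$ given by
$z_{l+1}=\min(C_{z_l}\setminus\beta)$. For $\alpha<\beta<\kappa$ let
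$\Lambda(\alpha,\beta)$ be the largest limit point of $C_\beta$ which
is at most $\alpha$, or $0$ if there is none. Todor\v{c}evi\'{c}'s
function $\rho$, with values in $\omega_1$, is defined by
$\rho(\alpha,\alpha)=0$ and
\begin{multline*}
\rho(\alpha,\beta)=\sup\Big(\big\{\otp(C_\beta\cap\alpha),\
\rho(\alpha,\min(C_\beta\setminus\alpha))\big\}\\
\cup\big\{\rho(\xi,\alpha):\xi\in
C_\beta\cap[\Lambda(\alpha,\beta),\alpha)\big\}\Big).
\end{multline*}
We need four of its properties. The first two are proved in
\cite{T2}, Sections 3.1 and 7.3 (see also \cite{Cu}). The other two
can be read off the definition.
\begin{enumerate}
\item[($\rho$1)] For $\beta<\kappa$ and $\nu<\omega_1$ the set
$\{\alpha\leq\beta:\rho(\alpha,\beta)\leq\nu\}$ is countable.
\item[($\rho$2)] If $\alpha\leq\beta\leq\gamma$, then
$\rho(\alpha,\gamma)\leq\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\}$
and
$\rho(\alpha,\beta)\leq\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}$.
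\item[($\rho$3)] If $\alpha<\beta$ is a limit point of $C_\beta$,
then $\rho(\alpha,\beta)=\ot(\alpha)$, and
$\rho(\xi,\beta)=\rho(\xi,\alpha)$ for every $\xi<\alpha$.
\item[($\rho$4)] If $\lambda<\alpha$ are consecutive elements of
$C_\beta$, then $\rho(\lambda,\alpha)\leq\rho(\alpha,\beta)$.
\end{enumerate}

Fix a well-ordering $\lhd$ of $H(\omega_3)$ and let $(h_k)_{k\geq1}$
enumerate the unary functions which are definable without parameters
in $(H(\omega_3),\in,\lhd,\vec{C})$. Then
$\hull(a)=\{h_k(a):k\geq1\}$ is the least elementary submodel
containing $a$. Several arguments are understood as a tuple. A
countable set which belongs to $\hull(a)$ is a subset of it. Hence, by
($\rho$1), we have the following.
\begin{enumerate}
\item[(H)] If $\beta<\kappa$ and $\nu<\omega_1$ belong to $\hull(a)$,
then so does every $\eta\leq\nu$ and every $\alpha\leq\beta$ with
$\rho(\alpha,\beta)\leq\nu$.
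\end{enumerate}

We close this section with two facts about finite trees. A
\textit{weight} is a number in $\{0\}\cup[1,\infty)$, and the weight
of a set is the sum of the weights of its elements.
\begin{lem}
\label{ltree} Consider a finite rooted tree with weighted leaves in
which every vertex has at most three children. Let $m(v)$ be the
weight of the set of leaves below $v$. If $v$ is not a leaf, let
$a(v)$ be $m(v)$ minus the largest value of $m$ at a child of $v$.
Then $\sum_v\sqrt{a(v)}$ is at most three times the total weight.
\end{lem}
\begin{proof}
We show by induction that the sum over the subtree with root $v$ is
at most $3(m(v)-\sqrt{m(v)})$. This is clear for leaves. Let $m_1\geq
m_2\geq m_3\geq0$ be the values at the children of $v$, so that
$a=m_2+m_3\leq2m_1$. The function $x\mapsto\sqrt{x}-\sqrt{x+a}$ is
non-decreasing, and so
\[ \sqrt{m_1}+\sqrt{m_2}+\sqrt{m_3}-\sqrt{m_1+a}\geq
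\big(1+\sqrt{1/2}-\sqrt{3/2}\big)\sqrt{a}\geq\sqrt{a}/3. \]
This gives the inductive step.
\end{proof}
A \textit{timed forest} is a set of vertices, some of which are
linked to a parent so that no cycle is formed, together with a linear
ordering of the links. The place of a link in this ordering is its
\textit{time}. We write $\tau(v)$ for the time of the link from $v$ to
its parent. If $v$ has no parent, then $\tau(v)$ is later than all
links. If $u$ is a descendant of $v$, then $\tau(u,v)$ is the latest
time of a link on the path from $u$ to $v$. We count $v$ among its own
descendants and put $\tau(v,v)=-\infty$.
\begin{lem}
\label{lforest} On every finite timed forest with weighted vertices
there exists a function $q\geq0$ such that the following hold.
\begin{enumerate}
\item[(1)] $\sum_v q(v)$ is at most four times the total weight, and
$q(v)$ is at least the weight of $v$.
\item[(2)] Let $F_1,F_2$ be sets of descendants of $v$, each of weight
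at least $h$. If $\tau(u_1,v)<\tau(u_2,v)<\tau(v)$ for all $u_1\in
F_1$ and $u_2\in F_2$, then $q(v)\geq\sqrt{h}$.
\end{enumerate}
\end{lem}
\begin{proof}
Initially give every vertex its own weight. Then insert the links in
order of time. At each moment every component has a top vertex, of
which all its vertices are descendants. When a link joins components
of weights $m$ and $m'$, give $\sqrt{\min\{m,m'\}}$ to the top of the
new component. Let $q(v)$ be the total given to $v$. Lemma
\ref{ltree}, applied to the binary trees which record the joins,
yields (1).

Before time $\tau(v)$ the vertex $v$ is the top of its component. Once
$F_1$ is in this component, the component has weight at least $h$.
Afterwards, and before time $\tau(v)$, it is joined by components whose
weights $m_l$ have sum at least $h$. Hence
$q(v)\geq\sum_l\sqrt{\min\{h,m_l\}}\geq\sqrt{h}$.
\end{proof}

\section{Walks and intervals}

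We start by recording the walks from a fixed ordinal as a family of
labelled intervals. The left ends are the maxima of the lower traces
of \cite{T2}.
\begin{defn}
Let $0<\beta<z<\kappa$ and let $z=z_0>\dots>z_n=\beta$ be the walk
from $z$ to $\beta$. Put
\[ \lambda_z(\beta)=\max_{l<n}\,\sup(C_{z_l}\cap\beta)
\quad\text{and}\quad \nu_z(\beta)=\rho(\beta,z_{n-1}). \]
If $\lambda_z(\beta)<\beta$, then the triple
$(\lambda,\beta,\nu)=(\lambda_z(\beta),\beta,\nu_z(\beta))$ is called
an interval of $z$, with left end $\lambda$, right end $\beta$ and
label $\nu$. It contains $\xi$ if $\lambda<\xi\leq\beta$. The set of
all intervals of $z$ is denoted by $\iii_z$.
\end{defn}
If $\lambda_z(\beta)=\beta$, then $\beta$ is a limit point of
$C_{z_{n-1}}$, and $\nu_z(\beta)=\ot(\beta)$ by ($\rho$3). For
$0<\xi<\beta$, the walk from $z$ to $\xi$ passes through $\beta$ if
and only if no $C_{z_l}$ with $l<n$ meets $[\xi,\beta)$, that is, if
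and only if $\lambda_z(\beta)<\xi$. In this case it begins with the
walk to $\beta$. So we have the following.
\begin{enumerate}
\item[(I)] Let $0<\xi<z$. An interval of $z$ contains $\xi$ if and
only if its right end lies on the walk from $z$ to $\xi$. Every point
of this walk other than $z$, except possibly $\xi$, is such a right
end. The left ends of these intervals do not decrease along the walk.
\end{enumerate}
In particular, only finitely many intervals of $z$ contain a given
point, and only finitely many have a given left end. For $y<z<\kappa$
let $\Delta(y,z)$ be the set of those members of the symmetric
difference $\iii_y\bigtriangleup\iii_z$ whose left end is less than
$y$.
\begin{lem}
\label{lcoh} The set $\Delta(y,z)$ is finite.
\end{lem}
\begin{proof}
Only finitely many intervals of $z$ contain $y$. So it is enough to
show that $(\lambda_z,\nu_z)$ and $(\lambda_y,\nu_y)$ agree at all but
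finitely many points below $y$. We use induction on $z$. Let
$\mu=\Lambda(y,z)$. By the coherence of $\vec{C}$ and ($\rho$3),
$(\lambda_z,\nu_z)$ and $(\lambda_\mu,\nu_\mu)$ agree below $\mu$. As
$\mu\leq y<z$, the inductive assumption takes care of the points below
$\mu$.

The set $C_z\cap[\mu,y)$ is finite. Hence all but finitely many points
of $[\mu,y)$ lie in one of finitely many gaps $(a,b)$, where $b\in
C_z$ and $a=\sup(C_z\cap b)$. For $\beta\in(a,b)$ we have
$\nu_z(\beta)=\nu_b(\beta)$ and
$\lambda_z(\beta)=\max\{a,\lambda_b(\beta)\}$. The latter differs from
$\lambda_b(\beta)$ only if $\beta$ is the right end of one of the
finitely many intervals of $b$ containing $a+1$. It remains to apply
the inductive assumption to $b$ and $y$.
\end{proof}
We say that an interval \textit{separates} two ordinals if it contains
exactly one of them.
\begin{lem}
\label{lsep} Let $0<p<p'<z$. Suppose that $\nu\geq\ot(p)$, that
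$\nu\geq\ot(p')$, and that every interval of $z$ separating $p$ and
$p'$ has label at most $\nu$. Then $\rho(p,p')\leq\nu$. Moreover, if
such an interval has ends $\lambda<\beta$, then
$\rho(p,\beta)\leq\nu$; and if it contains $p'$, then $p\leq\lambda$
and $\rho(p,\lambda)\leq\nu$.
\end{lem}
\begin{proof}
Let $\beta_0$ be the last common point of the walks from $z$ to $p$
and to $p'$. By (I), the right ends of the separating intervals are
the points which come after $\beta_0$ on one of these walks, except
possibly $p$ and $p'$. So, after $\beta_0$, the value of $\rho$ on any
two consecutive points of either walk is at most $\nu$. By ($\rho$2),
every point $\beta\leq\beta_0$ on either walk satisfies
$\rho(\beta,\beta_0)\leq\nu$, and hence also $\rho(p,\beta)\leq\nu$.

Now suppose that the interval contains $p'$ but not $p$. Then
$p\leq\lambda<p'$, and $\lambda=\max(C_{z_l}\cap p')$ for some point
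$z_l$ on the walk to $p'$. Since $C_{z_l}$ meets $[p,p')$, we have
$z_l\leq\beta_0$. The ordinals $\lambda$ and $z_{l+1}$ are consecutive
in $C_{z_l}$, so $\rho(\lambda,z_{l+1})\leq\nu$ by ($\rho$4). Two
applications of ($\rho$2) give $\rho(\lambda,\beta_0)\leq\nu$ and
$\rho(p,\lambda)\leq\nu$.
\end{proof}
For every finite $A\subseteq\kappa$ and every $k\geq1$ put
\[ \mmm_k(A)=A\cup\bigcup\big\{\Delta(y,z): y<z\text{ in }A
\text{ and }|\Delta(y,z)|\leq k\big\}. \]
This set increases with $k$ and with $A$. Although it is defined from
pairs, its size is linear in $|A|$.
\begin{lem}
\label{lcount} We have $|\mmm_k(A)|\leq2k|A|$.
\end{lem}
\begin{proof}
Let $J$ be the set of intervals in $\mmm_k(A)$. For every $I\in J$
choose a pair $e_I\in[A]^2$ with $I\in\Delta(e_I)$ and
$|\Delta(e_I)|\leq k$. Draw an arrow from $I$ to every other member of
$\Delta(e_I)$. All out-degrees are less than $k$, so the underlying
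graph can be properly coloured with $2k-1$ colours. Let $J'$ be a
largest colour class. The pairs $e_I$ with $I\in J'$ are distinct, and
it is enough to show that they form a forest on $A$.

Suppose that some of them form a cycle. Let $y$ be its least vertex
and let $e_I$ be an edge of the cycle at $y$. The interval $I$ belongs
to $\iii_u$ for exactly one of the two ends $u$ of $e_I$. Going around
the cycle, we find another edge $e_{I'}$ for which the same is true.
The left end of $I$ is less than $y$, and so less than both ends of
$e_{I'}$. Hence $I\in\Delta(e_{I'})$, contrary to the choice of $J'$.
\end{proof}
The next lemma shows that these small sets nevertheless generate a
large part of every infinite set.
\begin{lem}
\label{lhull} Every infinite subset of $\kappa$ contains a sequence
$x_1<x_2<\dots$ with the following property. For every $j\geq2$ there
exist $k\geq1$ and $a\in\mmm_k(\{x_j,x_{j+1}\})$ such that
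$x_1,\dots,x_j\in\hull(a)$.
\end{lem}
\begin{proof}
If $x<y<z$ and $\rho(x,z)>\rho(y,z)$, then $\rho(x,y)>\rho(y,z)$ by
($\rho$2). This cannot hold for all triples of an infinite increasing
sequence. So, by Ramsey's theorem, we may choose the sequence so that
$\rho(x_i,x_l)\leq\rho(x_j,x_l)$ whenever $i<j<l$.

Let $x_{j+1}=z_0>\dots>z_n=x_j$ be the walk. Choose $l$ for which
$\nu=\rho(z_{l+1},z_l)$ is largest and put $\beta=z_{l+1}$. Then
$\rho(\beta,z_0)\leq\nu$, and
$\rho(x_i,z_0)\leq\rho(x_j,z_0)\leq\nu$ for $i\leq j$. Hence
$\rho(x_i,\beta)\leq\nu$, and $x_1,\dots,x_j\in\hull(\beta,\nu)$ by
(H). If $\beta$ is the right end of an interval of $x_{j+1}$, then this
interval has label $\nu$ and belongs to $\Delta(x_j,x_{j+1})$; let $a$
be this interval. Otherwise $\beta=x_j$ and $\nu=\ot(x_j)$, and we
let $a=x_j$.
\end{proof}
Finally, we code $\iii_z$ by a subset of a well-ordered set. Let
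$W=\kappa\times\omega_1$, ordered lexicographically. The coordinates of
$w\in W$ are its \textit{position} $p(w)$ and its \textit{tag}
$\eta(w)$. We identify $\alpha<\kappa$ with $(\alpha,0)$.

The \textit{depth} of $I=(\lambda,\beta,\nu)\in\iii_z$ is the number
$e\in\omega$ of intervals of $z$ with the same left end and a larger
right end. The \textit{opening} of $I$ is $(\lambda,\nu,e)$ and the
\textit{closing} of $I$ is $(\beta,\lambda,\nu,e)$. Different
intervals of $z$ have different openings, and a closing determines
both the interval and its opening. At most $\omega_1$ openings and
closings have a given first entry $p$. By means of the $\lhd$-least
injection we identify them with distinct elements of $W$ of position
$p$.

Let $S_z\subseteq W$ be the set of openings and closings of the
intervals of $z$. All its elements have position less than $z$, and
only finitely many have any given position. If $y<z$, then $S_y$ and
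$S_z$ differ in only finitely many elements of position less than $y$.
This follows from Lemma \ref{lcoh}, since the depth of a common
interval can change only if its left end is that of a member of
$\Delta(y,z)$. For $u\in W$ define $\varphi_u:W\to\{0,1,2\}$ by
\[ \varphi_u(u)=2,\qquad \varphi_u(w)=1\text{ for }w\in S_{p(u)},
\qquad \varphi_u(w)=0\text{ otherwise}. \]
We obtain the following.
\begin{enumerate}
\item[(D)] If $u<v$ in $W$, then the set $\{w\leq
u:\varphi_u(w)\neq\varphi_v(w)\}$ is finite. Being definable from $u$
and $v$, it is a subset of $\hull(u,v)$.
\end{enumerate}

\section{The construction of the family}

This section and the next are devoted to the following theorem, which
contains Theorem A.
\begin{thm}
\label{t1} Let $\kappa=\omega_1$, or let $\kappa=\omega_2$ and assume
$\square_{\omega_1}$. Then for every $0<\ee<1$ there exists a compact
$\ee$-filling family over $\kappa$.
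\end{thm}
Fix a finite non-empty $A\subseteq\kappa$. Everything defined in this
section depends on $A$, apart from the sets $H_k(a)$ and the family
$\fff$ itself. We will distribute a total amount of at most $122|A|$
among the points of $A$. Most of it is first paid to elements of $W$
and only then passed on to $A$.
\medskip

\noindent \textbf{Loads.} Let $H_k(a)$ consist of the elements of $W$
among $h_1(a),\dots,h_k(a)$, together with the openings of those which
are closings. Then $|H_k(a)|\leq2k$, and the sets $H_k(a)$ increase to
$\hull(a)\cap W$. For $w\in W$ put
\[ N_k(w)=\big|\{a\in\mmm_k(A):w\in H_k(a)\}\big|
\quad\text{and}\quad
\ld(w)=\sum_{k\geq1}\frac{N_k(w)}{2^k\cdot4k^2}. \]
We call $\ld(w)$ the \textit{load} of $w$. By Lemma \ref{lcount} we
have $\sum_w\ld(w)\leq|A|$. For $i\in\omega$ let
\[ U_i=\{w\in W:\ld(w)<2^{40i}\}. \]
The load of a closing is at most the load of its opening. So if an
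opening is in $U_i$, then so are all its closings.

For $k,M\geq1$ consider the graph on $\{w:1\leq N_k(w)\leq M\}$ in
which distinct points are adjacent if both lie in $H_k(a)$ for some
$a\in\mmm_k(A)$. All degrees are less than $2kM$, so we may fix a
proper colouring with $2kM$ colours. We list the colour classes of all
these colourings as $(Q_j)_{j\geq1}$, using an enumeration of the
triples ($k$, $M$, colour) which does not depend on $A$.
\medskip

\noindent \textbf{Nodes.} We compare the functions $\varphi_u$ by their
first differences on $U_i$.
\begin{defn}
Let $B\subseteq W$ be finite and $i\in\omega$. An $i$-node of $B$ is a
pair $(t,g)$, where $t\in W$ and $g$ is the restriction of $\varphi_u$
to $\{w\in U_i:w<t\}$ for some $u\in B$. All such $u$ are called
members of the node, and they are divided into at most three parts
according to the value $\varphi_u(t)$. The node is splitting if $t\in
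U_i$ and at least two parts are non-empty.
\end{defn}
The splitting $i$-nodes are the inner vertices of a finite tree, whose
leaves are the classes of points $u\in B$ with the same restriction
$\varphi_u|U_i$. In particular there are fewer than $|B|$ of them.
Define
\[ B_0=A\cup(W\setminus U_0),\qquad
B_{d+1}=B_d\cup\{t:\text{some }(t,g)\text{ is a splitting $0$-node of
}B_d\}. \]
Then $|B_d|\leq2^{d+1}|A|$. Since $W\setminus B_0\subseteq
U_0\subseteq U_i$, we have the following.
\begin{enumerate}
\item[(B)] If $(t,g)$ is a splitting $i$-node of $B_d$, for any $i$,
then $t\in B_{d+1}$.
\end{enumerate}

Give every $u\in B_d$ the weight $1+\ld(u)$. The total weight is at
most $2^{d+2}|A|$. If $\node$ is a splitting $i$-node of $B_d$, let
$m(\node)$ be the square root of the weight of the set of its members
which lie outside a heaviest part. For all other nodes let
$m(\node)=0$. By Lemma \ref{ltree}, for fixed $d$ and $i$ we have
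\begin{equation}
\label{e1} \sum_{\node}m(\node)\leq12\cdot2^d|A|.
\end{equation}

Let $u$ be a member of an $i$-node $(t,g)$. The \textit{label} of the
node is the largest label of an interval of $p(u)$ which contains
$p(t)$ and whose opening is in $U_i$, or $0$ if there is no such
interval. It does not depend on $u$. Indeed, the openings in question
are exactly those $w\in U_i$ such that $p(w)<p(t)$, $g(w)=1$, and no
closing $w'$ of $w$ with $p(w')<p(t)$ satisfies $g(w')=1$.
\medskip

\noindent \textbf{Payments.} For all $d,j\geq1$ and $i\in\omega$ we
apply the following two rules.
\begin{enumerate}
\item[(R1)] Let $\node=(t,g)$ be a splitting $i$-node of $B_d$ with
label $\ell$. From the sequence $(h_k(t,\ell))_{k\geq1}$ keep the
terms which lie in $B_d\cap U_i$ and are at most $t$. Let
$w_1>w_2>\dots$ be those kept terms which are smaller than all earlier
kept terms. We pay $m(\node)/(l(l+1))$ to $w_l$. Let $b_{d,i}(w)$ be
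the total paid to $w$ by all such nodes.
\item[(R2)] Form a timed forest whose vertices are the $i$-nodes
$(t,g)$ of $B_d$ with $t\in B_{d+1}$, weighted by $m$. If $(t,g)$ has
label $\ell$, let $k$ be least such that $t'=h_k(t,\ell)$ belongs to
$B_{d+1}\cap U_i\cap Q_j$ and $t'<t$. The parent of $(t,g)$ is
$(t',g')$, where $g'$ is the restriction of $g$ below $t'$. If there
is no such $k$, then there is no parent. The links are ordered
lexicographically by $(k,t)$, with ties broken arbitrarily. Let $q$ be
given by Lemma \ref{lforest} and put $b_{d,i,j}(w)=\sum_gq(w,g)$.
\end{enumerate}
Now set
\[ b(w)=\ld(w)+\sum_{d\geq1}\sum_{i\geq0}4^{-d}2^{-i}
\Big(b_{d,i}(w)+\sum_{j\geq1}2^{-j}b_{d,i,j}(w)\Big). \]
By (\ref{e1}) and Lemma \ref{lforest}(1) we have
$\sum_wb(w)\leq121|A|$. Finally, for $x\in A$ put
\begin{equation}
\label{e2} b^*(x)=\ld(x)+\sum_{k\geq1}\
\sum_{\substack{a\in\mmm_k(A)\\ x\in H_k(a)}}\ \sum_{w\in H_k(a)}
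\frac{b(w)}{2^k\cdot2k\cdot N_k(w)}.
\end{equation}
For fixed $k$ and $w$ there are $N_k(w)$ possibilities for $a$, each
with at most $2k$ possibilities for $x$. Hence $\sum_{x\in
A}b^*(x)\leq122|A|$, and the set
\[ G(A)=\{x\in A:b^*(x)\leq122/(1-\ee)\} \]
has at least $\ee|A|$ elements. We let $\fff$ consist of all subsets
of the sets $G(A)$, for $A\subseteq\kappa$ finite and non-empty. This
family is $\ee$-filling over $\kappa$.

\section{Compactness of the family}

Suppose, towards a contradiction, that all finite subsets of some
infinite set belong to $\fff$. Let $x_1<x_2<\dots$ be the sequence in
this set given by Lemma \ref{lhull} and put
\[ \nnn=\bigcup_{j\geq1}\hull(x_1,\dots,x_j). \]
This is a countable elementary submodel. Choose finite sets $A_n$ with
$x_1,\dots,x_n\in G(A_n)$. From now on all the objects of the previous
section are computed from $A_n$. We suppress the index $n$. The word
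\textit{eventually} means for all large $n$, and \textit{bounded} means
bounded as $n$ varies. Lemma \ref{lhull} gives the following.
\begin{enumerate}
\item[(N)] For every finite $s\subseteq\nnn\cap W$ there exist $k$ and
$a$ such that $s\subseteq H_k(a)$ and, eventually, $a\in\mmm_k(A_n)$.
\end{enumerate}
By passing to a subsequence of $(A_n)$ we may assume that the
following hold for every $w\in\nnn\cap W$. Each of the statements
$w\in U_i$, $w\in B_d$ and $w\in Q_j$ is eventually true or eventually
false. Each of the numbers $N_k(w)$ is bounded or tends to infinity.
\begin{defn}
An element $w\in\nnn\cap W$ is tame if $N_k(w)$ is bounded for every
$k$. Otherwise it is wild.
\end{defn}
\begin{lem}
\label{ltame} Let $w\in\nnn\cap W$.
\begin{enumerate}
\item[(1)] If $w$ is tame, then $b(w)$ is bounded. In particular, for
all large $i$, eventually $w\in U_i$.
\item[(2)] If $w$ is wild, then for every $i$, eventually $w\notin
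U_i$.
\item[(3)] If $\hull(w)$ contains a tame element, then $w$ is tame.
\item[(4)] Every $x_j$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Apply (N) to $\{w,x_1\}$. By (\ref{e2}), eventually
$b(w)\leq2^k\cdot2k\cdot N_k(w)\,b^*(x_1)$, and the right-hand side is
bounded.\\
(2) If some $N_k(w)$ tends to infinity, then so does $\ld(w)$.\\
(3) Let $w'=h_l(w)\in W$ and fix $k$. The elements of $H_k(a)$ are
values at $a$ of finitely many definable functions, which do not
depend on $a$. Composing these with $h_l$, we find $k'\geq k$ such
that, for every $a$, $w\in H_k(a)$ implies $w'\in H_{k'}(a)$. Hence
$N_k(w)\leq N_{k'}(w')$.\\
(4) Eventually $\ld(x_j)\leq b^*(x_j)\leq122/(1-\ee)$.
\end{proof}
The contradiction will come from Lemma \ref{ltame}(1). We first single
out a limit branch through the trees of nodes.

Let $R_d$ be the set of tame elements which are eventually in $B_d$.
These sets increase with $d$ and contain every $x_j$. Let $\gamma_d\in
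W$ be the supremum of the first $\omega$ elements of $R_d$. The
sequence $(\gamma_d)$ is non-increasing, so we may fix $d\geq1$ with
$\gamma_{d-1}=\gamma_d=\gamma_{d+1}$. Call this value $\gamma$, and
let $V^-\subseteq V\subseteq V^+$ be the parts of $R_{d-1}$, $R_d$ and
$R_{d+1}$ below $\gamma$. Each of these three sets has order type
$\omega$ and is cofinal in $\gamma$.

Choose $z_1<z_2<\dots$ in $V^-$ such that the functions
$\varphi_{z_l}$ converge pointwise on the countable set $\nnn\cap W$.
The limit $\varphi$ takes only the values $0$ and $1$. For tame $u$ let
\[ \pi(u)=\min\{w:w\text{ is tame and }\varphi_u(w)\neq\varphi(w)\}. \]
As $\varphi_u(u)=2$, this is well defined and $\pi(u)\leq u$. By the
convergence, the sequence $(\pi(z_l))$ takes each value finitely many
times. So we may assume that it is strictly increasing.

Let $u,v$ be tame and $t\leq\min\{\pi(u),\pi(v)\}$. By (D), the
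functions $\varphi_u$ and $\varphi_v$ differ below $t$ at only
finitely many points. These points are in $\nnn$, and so they are wild.
Lemma \ref{ltame}(2) yields the following.
\begin{enumerate}
\item[(A)] For every $i$, eventually $\varphi_u$ and $\varphi_v$ agree
on $\{w\in U_i:w<t\}$.
\end{enumerate}
Suppose in addition that $u,v\in R_e$ and $\pi(u)<\pi(v)$. Then, for
large $i$, eventually $u$ and $v$ lie in different parts of a
splitting $i$-node of $B_e$ with first coordinate $\pi(u)$. So
$\pi(u)\in R_{e+1}$ by (B). Taking $u=z_l$ and $v=z_{l+1}$ we see that
$\pi(z_l)\in V$. Hence the sequence $(\pi(z_l))$ is cofinal in
$\gamma$. Taking $v=z_l$ for large $l$, we now get
\[ \pi(V^-)\subseteq V\quad\text{and}\quad\pi(V)\subseteq V^+. \]

For $i\in\omega$ let $\sigma_i$ be the least tame $w<\gamma$ which is
eventually outside $U_i$, and let $\sigma_i=\gamma$ if there is none.
In the first case $\sigma_i\in V^-$. The sequence $(\sigma_i)$ is
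non-decreasing. Since $V^-$ has order type $\omega$, Lemma
\ref{ltame}(1) shows that every $t<\gamma$ is less than $\sigma_i$ for
large $i$. The purpose of $\sigma_i$ is the following.
\begin{enumerate}
\item[(S)] An element of $\nnn\cap W$ below $\sigma_i$ is eventually in
$U_i$ if and only if it is tame.
\end{enumerate}

Let $t\in V^+$ and choose $z=z_l$ with $\pi(z)>t$. For large $n$, let
$\node_i(t)$ be the $i$-node of $B_d$ which has first coordinate $t$
and has $z$ as a member. The finitely many intervals of $p(z)$
containing $p(t)$ belong to $\nnn$, and so do their openings. Let
$\ell(t)$ be the largest label of such an interval whose opening is
tame, or $0$ if there is none.
\begin{lem}
\label{lspine} Let $t\in V^+$ and $t<\sigma_i$.
\begin{enumerate}
\item[(1)] Every $u\in V$ with $\pi(u)\geq t$ is eventually a member
of $\node_i(t)$.
\item[(2)] Eventually the label of $\node_i(t)$ is $\ell(t)$. The
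ordinal $\ell(t)$ does not depend on the choice of $z$.
\item[(3)] Let $E\subseteq V$ be finite and non-empty, with $\pi(u)=t$
for all $u\in E$. Then eventually $\node_i(t)$ is splitting and
$m(\node_i(t))^2\geq\sum_{u\in E}(1+\ld(u))$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from (A). The openings which occur in the definition
of $\ell(t)$ are below $t$, so (2) follows from (S) and (1). For (3),
note that eventually $t\in U_i$. By (1), any prescribed finite number
of the points $z_l$ with $\pi(z_l)>t$ eventually lie in the part of
$\node_i(t)$ which corresponds to the value $\varphi(t)$. The members
of $E$ lie in the other parts. The weight of $E$ is bounded, so
eventually the first part is at least as heavy as $E$. Either $E$ or
this part lies outside the chosen heaviest part.
\end{proof}
The following lemma is the reason for using both openings and
closings. It says that the labels are large enough, even though they
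ignore all intervals with a wild opening.
\begin{lem}
\label{lroot} Every infinite $Z\subseteq V^+$ contains an element $r$
such that $r\in\hull(t,\ell(t))$ for all but finitely many $t\in Z$.
\end{lem}
\begin{proof}
The set $Z$ has order type $\omega$ and is cofinal in $\gamma$. If all
large elements of $Z$ have the same position, then each of them is in
the hull of every later one, by (H). So we may assume that every
position occurs only finitely many times in $Z$, and that $0$ does not
occur. Then for every $t\in Z$ we have $p(t)<p(z_l)$ for large $l$. Put
\[ \theta(t)=\max\{\ell(t),\eta(t),\ot(p(t))\}\in\hull(t,\ell(t)). \]
Let $K(t)$ be the set of closings $w\in\nnn$ such that $\varphi(w)=1$
and the interval determined by $w$ contains $p(t)$.

The set $K(t)$ is finite. Indeed, any two of its elements are closings
of intervals of $p(z_l)$ for large $l$. By (I), their right ends are
different, and the one with the larger right end has the
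lexicographically smaller pair (left end, depth). An infinite $K(t)$
would therefore give an infinite decreasing sequence of such pairs. Let
$\theta^+(t)$ be the maximum of $\theta(t)$ and the labels of the
elements of $K(t)$.
\medskip

\noindent \textit{Claim. Let $s,t\in Z$ with $p(s)<p(t)$ and
$\theta(s)\leq\theta(t)$. Let $z=z_l$ satisfy $\pi(z)>t$ and
$p(z)>p(t)$. Among the intervals of $p(z)$ which separate $p(s)$ and
$p(t)$, let $I$ be any one with the largest label $\nu$. If
$\nu>\theta(t)$, then $I$ contains $p(s)$ and its closing is in
$K(s)$.}
\medskip

To prove the claim, note that $I\in\nnn$, that Lemma \ref{lsep} applies
with this $\nu$, and that $\eta(s)\leq\nu$. Let $\lambda<\beta$ be the
ends of $I$. If $I$ contained $p(t)$, then we would have
$\rho(p(s),\lambda)\leq\nu$. By (H), $s$ would be in the hull of the
opening of $I$. By Lemma \ref{ltame}(3) this opening would be tame, and
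so $\nu\leq\ell(t)\leq\theta(t)$, which is false. Hence $I$ contains
$p(s)$, and $\beta<p(t)$. Since $\rho(p(s),\beta)\leq\nu$, the same
reasoning shows that the closing $w$ of $I$ is tame. As $w<t<\pi(z)$,
we get $\varphi(w)=\varphi_z(w)=1$. The claim is proved.

Thus, for $s,t,z$ as in the claim, all separating intervals have label
at most $\max\{\theta(t),\theta^+(s)\}$. By Lemma \ref{lsep},
\begin{equation}
\label{e3} \rho(p(s),p(t))\leq\max\{\theta(t),\theta^+(s)\}.
\end{equation}
Let $Z'$ be the set of all $t\in Z$ such that
$\theta(t)\leq\theta(t')$ for every later $t'\in Z$. This set is
infinite. Choose $s\in Z'$ with $\theta^+(s)$ least. Then choose $r\in
Z'$ whose position exceeds $p(s)$ and the positions of all elements of
$K(s)$.

We show that $\theta^+(r)=\theta(r)$. Otherwise some $w\in K(r)$ has
label $\theta^+(r)>\theta(r)$. For large $l$ it is the closing of an
interval $I$ of $p(z_l)$. This interval contains $p(r)$. It does not
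contain $p(s)$, since $p(w)\geq p(r)$ and so $w\notin K(s)$. Its label
is at least $\max\{\theta(r),\theta^+(s)\}$, and hence it is the largest
label of an interval separating $p(s)$ and $p(r)$. This contradicts the
claim.

Now let $t\in Z$ with $p(t)>p(r)$. Then
$\theta^+(r)=\theta(r)\leq\theta(t)$. By (\ref{e3}), with $r$ in place
of $s$, we have $\rho(p(r),p(t))\leq\theta(t)$. Also
$\eta(r)\leq\theta(t)$. So $r\in\hull(t,\ell(t))$ by (H).
\end{proof}
Let $n_i$ be the number, possibly infinite, of elements of $V$ below
$\sigma_i$. We will use (R1) to show that $n_i$ grows quickly, and
then (R2) to show that it cannot.
\begin{lem}
\label{lgrow} For all large $i$ we have $n_i>2^{8i}$.
\end{lem}
\begin{proof}
Suppose that $n_i\leq2^{8i}$ for infinitely many $i$. For such $i$ we
have $\sigma_i<\gamma$, and the inequality persists if we increase $i$
without changing $\sigma_i$. So there is an infinite set $L$ such that
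$n_i\leq2^{8i}$ and $\sigma_i<\sigma_{i+1}$ for all $i\in L$.

Fix $i\in L$ and put $t_i=\pi(\sigma_i)$. Since $\sigma_i\in V^-$, we
have $t_i\in V$. Also $t_i\leq\sigma_i<\sigma_{i+1}$, and eventually
$\ld(\sigma_i)\geq2^{40i}$. By Lemma \ref{lspine}, eventually
$\node_{i+1}(t_i)$ is splitting, has label $\ell(t_i)$, and satisfies
$m(\node_{i+1}(t_i))\geq2^{20i}$.

Apply (R1) to this node. By (S), a term $h_k(t_i,\ell(t_i))$ is
eventually kept if it belongs to $V$ and is at most $t_i$, and otherwise
it is eventually not kept. There are at most $n_i+1$ such elements of
$V$. Let $v_i$ be the least element of $V\cap\hull(t_i,\ell(t_i))$. It
occurs at a fixed place in the sequence. So eventually it is one of the
first $n_i+1$ elements paid by the node, and
\begin{equation}
\label{e4} b(v_i)\geq
4^{-d}\,2^{-i-1}\,\frac{2^{20i}}{(2^{8i}+1)(2^{8i}+2)}.
\end{equation}

Some element of $V$ belongs to $\hull(t_i,\ell(t_i))$ for infinitely
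many $i\in L$. This is clear if $\{t_i:i\in L\}$ is finite, and
otherwise it follows from Lemma \ref{lroot}. As $V$ has order type
$\omega$, some $v\in V$ equals $v_i$ for infinitely many $i\in L$. The
right-hand side of (\ref{e4}) tends to infinity with $i$. So $b(v)$ is
unbounded, contrary to Lemma \ref{ltame}(1).
\end{proof}
\begin{proof}[Proof of Theorem \ref{t1}]
It remains to reach a contradiction from the assumption made at the
beginning of this section. Let $r$ be given by Lemma \ref{lroot} for
$Z=V^+$. The set
\[ Z_0=\{t\in V^+:t<r\text{ or }r\notin\hull(t,\ell(t))\} \]
is finite and does not contain $r$. Apply (N) to $Z_0\cup\{r\}$ to get
$k$, and let $M$ be a bound for $N_k(r)$. One of the finitely many
colour classes for $k$ and $M$ eventually contains $r$. This gives $j$
such that eventually $r\in Q_j$ and $Q_j\cap Z_0=\varnothing$.

Let $T=V^+\setminus Z_0$. For $t\in T\setminus\{r\}$ let $k(t)$ be the
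least $k$ such that $h_k(t,\ell(t))$ is an element of $V^+$ which is
less than $t$ and is eventually in $Q_j$. It exists because $r$ is such
an element. We call $h_{k(t)}(t,\ell(t))$ the parent of $t$; it belongs
to $T$. In this way $T$ becomes a tree with root $r$. We order its links
lexicographically by $(k(t),t)$. This is a well-ordering, so we may take
the times to be ordinals, with $\tau(r)$ the order type of the set of
all links.

Compare $T$ with the forest of (R2) for $d$, $i$ and $j$. Let $t\in T$
and $t<\sigma_i$. If $t$ has parent $t'$, then by (S) and Lemma
\ref{lspine}, eventually the parent of $\node_i(t)$ is $\node_i(t')$
and it is found at the index $k(t)$. If $t=r$, then every fixed index
eventually fails to give a parent. So the link from $\node_i(r)$, if
there is one, is eventually later than any given finite set of the
former links. Thus the map $t\mapsto\node_i(t)$ eventually preserves
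the links, and the order of their times, on any given finite subtree of
$T$ below $\sigma_i$.

For $t\in V^+$ let $s(t)$ be the number of $u\in V$ with $\pi(u)=t$.
This number is finite. Otherwise we could fix $i$ with $t<\sigma_i$, and
Lemmas \ref{lspine}(3) and \ref{lforest}(1) would make $b(t)$
unbounded. Whenever $t<\sigma_i$, eventually
$m(\node_i(t))\geq\sqrt{s(t)}$. For $Y\subseteq V^+$ put
\[ \|Y\|_i=\sum_{t\in Y,\ t<\sigma_i}\sqrt{s(t)}\ \in[0,\infty]. \]
This quantity is non-decreasing in $i$. Since $\pi(u)\leq u$, we have
$\|V^+\|_i\geq\sqrt{n_i}$. So, by Lemma \ref{lgrow},
\begin{equation}
\label{e5} \|T\|_i\geq16^i-O(1).
\end{equation}

For $v\in T$ and an ordinal $\xi\leq\tau(v)$ let $T(v,\xi)$ be the set
of descendants $u$ of $v$ with $\tau(u,v)<\xi$. In particular
$T(v,0)=\{v\}$ and $T(r,\tau(r))=T$. We claim that for every $v\in T$
there exists $i(v)$ such that
\begin{equation}
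\label{e6} \min\big\{\|T(v,\xi')\|_i,\ \|T(v,\xi)\setminus
T(v,\xi')\|_i\big\}\leq8^i
\end{equation}
whenever $i\geq i(v)$ and $\xi'<\xi\leq\tau(v)$. Indeed, suppose that
(\ref{e6}) fails for some $i$, $\xi'$ and $\xi$. Choose finite subsets
$F_1,F_2$ of the two sets, lying below $\sigma_i$, with
$\|F_1\|_i,\|F_2\|_i>8^i$. Eventually their images in the forest of (R2)
satisfy the assumptions of Lemma \ref{lforest}(2) at the vertex
$\node_i(v)$, with $h=8^i$. Hence eventually
\[ b(v)\geq4^{-d}\,2^{-i-j}\,8^{i/2}. \]
As $b(v)$ is bounded, this can happen for only finitely many $i$.

Call $Y\subseteq T$ \textit{full} if $\|T\setminus Y\|_i=O(8^i)$. The
set $T$ is full. Choose a full set $Y=T(v,\xi)$ with $\xi$ as small as
possible. By (\ref{e5}) we have $\xi>0$, and there exists $i_0\geq i(v)$
such that $\|Y\|_i>2\cdot8^{i+1}$ for all $i\geq i_0$.

Let $\xi'<\xi$ and put $Y'=T(v,\xi')$ and $Y''=Y\setminus Y'$. By
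(\ref{e6}), for every $i\geq i_0$ one of the numbers $\|Y'\|_i$ and
$\|Y''\|_i$ is at most $8^i$, and so the other exceeds $8^{i+1}$. Both
are non-decreasing in $i$. Hence the smaller one belongs to the same set
for all $i\geq i_0$, and the other set is full. By the choice of $\xi$
the set $Y'$ is not full. We conclude that, for every $\xi'<\xi$,
\[ Y''\text{ is full}\quad\text{and}\quad\|Y'\|_{i_0}\leq8^{i_0}. \]
If $\xi$ is a limit ordinal, then $Y$ is the increasing union of the
sets $Y'$. So $\|Y\|_{i_0}\leq8^{i_0}$, which is false. If
$\xi=\xi'+1$, then the non-empty set $Y''$ consists of the vertices
which are joined to $v$ by the link of time $\xi'$. That is,
$Y''=T(v',\xi')$, where $v'$ is the vertex with $\tau(v')=\xi'$. This
contradicts the choice of $\xi$. Therefore $\fff$ is compact.
\end{proof}
\noindent \textbf{Consequences.} By a theorem of Jensen \cite{J},
$\square_{\omega_1}$ holds unless $\omega_2$ is a Mahlo cardinal in
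$L$. The two corollaries below make up Theorem B.
\begin{cor}
\label{c1} If $P(\omega_2,\omega)$ holds, then $\omega_2$ is a Mahlo
cardinal in $L$. If $\mathfrak{c}\leq\omega_2$ and
$P(\mathfrak{c},\omega)$ holds, then $\mathfrak{c}=\omega_2$ and
$\omega_2$ is a Mahlo cardinal in $L$.
\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{t1} and Jensen's theorem.
For the second we also use that, by Theorem \ref{t1},
$P(\omega_1,\omega)$ is false.
\end{proof}
\begin{cor}
\label{c2} If ZFC is consistent, then so is ZFC together with Martin's
axiom, $\mathfrak{c}=\omega_2$ and the existence, for every $0<\ee<1$,
of a compact $\ee$-filling family over $\ccc$.
\end{cor}
\begin{proof}
Force Martin's axiom and $\mathfrak{c}=\omega_2$ over $L$ by the usual
ccc iteration. Cardinals are preserved, so a
$\square_{\omega_1}$-sequence of $L$ remains one in the extension. Apply
Theorem \ref{t1} there and transfer the family to $\ccc$ by a
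bijection.
\end{proof}
Together with Fremlin's consistency result, Corollary \ref{c2} shows
that $P(\mathfrak{c},\omega)$ is independent of
$\mathrm{ZFC}+\neg\mathrm{CH}$, granted the consistency of the large
cardinals used in \cite{F}. By \cite{DK}, none of the families in
Corollary \ref{c2} is $C$-measurable.
\begin{rem}
The proof depends on the labels being countable ordinals. This is what
gives (H), and through it Lemmas \ref{lhull} and \ref{lroot}. We do not
know whether $P(\omega_3,\omega)$ fails in $L$, nor whether ZFC proves
$P(\kappa,\omega)$ for some cardinal $\kappa$.
\end{rem}

\section{Connections with Banach spaces}

Let $\fff$ be a hereditary family of finite subsets of $\kappa$ which
contains all singletons. As in \cite{DK}, let $X_\fff$ be the completion
of $c_{00}(\kappa)$ under the norm
\[ \|x\|_\fff=\sup_{s\in\fff}\sum_{\alpha\in s}|x(\alpha)|, \]
and let $(e_\alpha)_{\alpha<\kappa}$ be its unit vector basis. A
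sequence in a Banach space is \textit{Ces\`{a}ro summable} if its
arithmetic means converge in norm. For the compact $C$-measurable
families over $\ccc$ studied in \cite{DK}, some sequence of distinct
basis vectors is always Ces\`{a}ro summable. The families of Theorem
\ref{t1} behave in the opposite way.
\begin{prop}
\label{p1} Let $\kappa$ be as in Theorem \ref{t1}, let $0<\ee<1$, and
let $\fff$ be a compact $\ee$-filling family over $\kappa$. Then the
following hold.
\begin{enumerate}
\item[(1)] The set $\{e_\alpha:\alpha<\kappa\}\cup\{0\}$ is weakly
compact in $X_\fff$, and $\|\sum_{\alpha\in
A}e_\alpha\|_\fff\geq\ee|A|$ for every finite $A\subseteq\kappa$. No
sequence of distinct vectors $e_\alpha$ is Ces\`{a}ro summable.
\item[(2)] Some reflexive Banach space has a bounded subset of
cardinality $\kappa$ in which no sequence of distinct vectors is
Ces\`{a}ro summable.
\end{enumerate}
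\end{prop}
\begin{proof}
(1) The family $\fff$ contains all singletons and is a closed subset of
$2^\kappa$. Sending $x$ to the function $s\mapsto\sum_{\alpha\in
s}x(\alpha)$ embeds $X_\fff$ isomorphically in $C(\fff)$. The image of
a sequence of distinct basis vectors is bounded and tends to $0$
pointwise. So every such sequence is weakly null, and weak compactness
follows from the Eberlein--\v{S}mulian theorem. The norm estimate is the
filling property. The arithmetic means of such a sequence are therefore
weakly null and have norm at least $\ee$, so they do not converge in
norm.\\
(2) By the theorem of Davis, Figiel, Johnson and Pe{\l}czy\'{n}ski
\cite{DFJP}, every weakly compact subset of a Banach space is contained
in the image of the unit ball of a reflexive space under a bounded
operator. Choose one preimage in this ball for each $e_\alpha$. Bounded
operators preserve Ces\`{a}ro summability, so the result follows from
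(1).
\end{proof}

\end{document}
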